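\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
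\newtheorem{definition}[lemma]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[A Ratner theorem for expanding endomorphisms]{A Ratner theorem for $u$-Gibbs measures of expanding endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $u$-Gibbs measures of real-analytic expanding maps, in every dimension and with no assumption of irreducibility or non-integrability. Up to a finite cover, each ergodic one is an average of measures equivalent to volume on compact analytic submanifolds, and the conjugacy with the algebraic model sends these submanifolds to closed orbits of connected subgroups. For a $C^\infty$ local diffeomorphism of any closed manifold, we show that an ergodic $u$-Gibbs measure with positive center exponents is absolutely continuous along a lamination which contains the unstable leaves and is independent of the past to infinite order. The proofs replace the stopping times of the factorization method by an entropy argument.
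\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A measure rigidity theorem says that regularity of an invariant measure in one direction spreads to other directions, until some geometric object stops it. In its strongest form, the theorem also lists these objects. The model is Ratner's theorem: an ergodic measure of a unipotent flow is the Haar measure of a closed orbit \cite{Ra,MT}. Classifications of the same strength were obtained by Benoist and Quint \cite{BQ} for random walks on homogeneous spaces, and by Eskin and Mirzakhani \cite{EM} for moduli spaces, where the factorization method was introduced.

In smooth dynamics, the place of unipotent invariant measures is taken by the $u$-Gibbs measures of Pesin and Sinai \cite{PS}. Brown and Rodriguez Hertz \cite{BRH} brought the method to random surface diffeomorphisms. For a one-dimensional expanding center, Katz \cite{Ka} derived the SRB property from a quantitative non-integrability condition (QNI), which Eskin, Potrie and Zhang \cite{EPZ} characterized in dimension three. Alvarez, Leguil, Obata and Santiago \cite{ALOS} obtained a $C^2$ result for Anosov diffeomorphisms of $\T^3$, where uniqueness had been suggested by the experiments of \cite{GMK}. In arbitrary dimension, Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} proved that QNI gives extra invariance.

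The non-invertible case was taken up by Cantarino and Santiago \cite{CS}. Their theorem concerns strongly transitive partially hyperbolic $C^2$ endomorphisms of $\T^2$. It states that a fully supported ergodic $u$-Gibbs measure with positive center exponent is absolutely continuous, unless the map is \emph{special}, that is, unless the unstable direction does not depend on the past. They point to the dimension of the center as a main obstacle to going further. They also build a non-special expanding map with infinitely many $u$-Gibbs measures, carried by compact unstable leaves.

These theorems of smooth dynamics draw regularity from non-integrability, and do not identify the measure when it fails. Yet rigidity can persist in that case for arithmetic reasons, as an irrational linear foliation shows. In this paper we treat both mechanisms at once, for a center of any dimension, and obtain a classification for all analytic expanding maps.

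\subsection{Statement of the main results}
Let $f$ be a $C^\infty$ local diffeomorphism of a closed connected manifold $M$ of dimension $d$. Let $X$ be the space of orbits $x=(x_n)_{n\in\Z}$ and put $\pi(x)=x_0$. We write $f$ also for the shift on $X$, and identify invariant measures on $M$ with their lifts to $X$. An ergodic measure $\mu$ is \emph{expanding} if all its Lyapunov exponents are positive. Almost every orbit $x$ then has a Pesin unstable manifold $W(x)\subset X$, a copy of $\R^d$ on which $\pi$ is a local diffeomorphism.

A \emph{Gibbs lamination} for $\mu$ is a measurable invariant family of connected smooth submanifolds $\cV(x)\subset W(x)$ along which the conditional measures of $\mu$ are absolutely continuous (Definition~\ref{d.gibbs}). In the main example $f$ is \emph{partially hyperbolic}: it has a strictly invariant, uniformly expanded cone field. Every orbit $x$ then has a strong unstable leaf, which depends continuously on $x$, and $\mu$ is \emph{$u$-Gibbs} when these leaves form a Gibbs lamination. Here $\mu$ is expanding when its center exponents are positive.

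\begin{maintheorem}\label{t.A}
Let $\mu$ be an ergodic expanding measure of a $C^\infty$ local diffeomorphism $f$, and let $\cV$ be a Gibbs lamination. Then there is a Gibbs lamination $\cU\supset\cV$ with the following property. For $\mu$-almost every $p\in M$ and almost every pair of orbits $x,y\in\pi^{-1}(p)$, the germs of $\cU(x)$ at $x$ and of $\cU(y)$ at $y$ project to germs at $p$ that are tangent to infinite order. If $f$ is real-analytic, the leaves of $\cU$ are analytic and these two germs coincide.
\end{maintheorem}

Thus an ergodic $u$-Gibbs measure with positive center exponents is absolutely continuous, unless almost all the unstable leaves through a typical point are tangent to infinite order to one proper submanifold. In that case the measure is regular along this submanifold. No transitivity or full support is needed.

Now let $f$ be uniformly expanding. By the theorems of Shub \cite{Sh} and Gromov \cite{Gr}, after lifting to a finite cover there is a homeomorphism $h\colon M\to\Gamma\backslash N$ conjugating $f$ to an algebraic map. Here $N$ is a simply connected nilpotent Lie group, $\Gamma$ is a lattice, and the map is induced by an expanding automorphism $A$ of $N$ with $A\Gamma\subset\Gamma$. In general $h$ is only H\"older continuous.

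\begin{maintheorem}\label{t.B}
Let $f$ be a real-analytic expanding map, conjugate by $h$ to $A$ as above. Let $\mu$ be an ergodic measure with a Gibbs lamination $\cV$, for instance an ergodic $u$-Gibbs measure. Then there is a measurable family of compact connected real-analytic submanifolds $\cL(p)\ni p$, with $f(\cL(p))=\cL(f(p))$, such that almost everywhere:
\begin{enumerate}
\item $\pi(\cV(x))\subset\cL(\pi(x))$;
\item the conditional measure of $\mu$ given $\cL$ is equivalent to the volume of $\cL(p)$;
\item $h(\cL(p))$ is a closed orbit of a connected Lie subgroup of $N$.
\end{enumerate}
If $M=\T^d$, the sets $h(\cL(p))$ are cosets of subtori which form one periodic cycle of $A$.
\end{maintheorem}

Equivalent ergodic measures are equal, so $\mu$ is determined by the distribution of $\cL$. This remaining freedom is real: the product of Lebesgue measure with any invariant measure of the doubling map is $u$-Gibbs for $(x,y)\mapsto(3x,2y)$.

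\subsection{Some applications}
Theorem~\ref{t.B} identifies the only obstruction to uniqueness of $u$-Gibbs measures on tori.

\begin{corollary}\label{c.1}
Let $f$ be a real-analytic, expanding and partially hyperbolic map of $\T^d$. The following are equivalent:
\begin{enumerate}
\item[(a)] the absolutely continuous invariant measure is the only $u$-Gibbs measure;
\item[(b)] every unstable leaf has a dense forward orbit;
\item[(c)] $h$ maps no unstable leaf into a coset of a proper $A$-periodic subtorus.
\end{enumerate}
\end{corollary}

Special maps are allowed here. For $d=2$, Theorem~\ref{t.B} says that an ergodic $u$-Gibbs measure is either absolutely continuous or carried by closed unstable curves. For analytic expanding maps, this answers the measure-theoretic form of \cite[Problem 1]{CS}.

As with Ratner's theorem, applying the classification to a product gives rigidity of conjugacies. Related results under other hypotheses are in \cite{GRH,KS2}.

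\begin{corollary}\label{c.2}
Let $f$ satisfy the conditions of Corollary~\ref{c.1}. If a topological conjugacy from $f$ to another real-analytic expanding map is $C^\infty$ along the unstable leaves of $f$, then it is an analytic diffeomorphism.
\end{corollary}

Our results need more regularity than \cite{CS}, so they do not contain its $C^2$ theorem, and they say nothing about zero or negative exponents. Analyticity serves only to pass from infinite jets to whole leaves. We leave the following open.

\begin{problem}
Does Theorem~\ref{t.B} hold for $C^\infty$ expanding maps?
\end{problem}

\subsection{An idea of the argument}
We enlarge $\cV$ to a Gibbs lamination $\cU$ of maximal dimension and proceed as follows.

\begin{itemize}
\item Normal forms place the leaves of $\cU$ in a vector space, and $\mu$ induces a quotient measure there. By maximality, this measure looks the same from at most countably many leaves.
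\item Two points $x,x'$ of a leaf see the same quotient measure. After time $t$ they see it deformed by two different linear maps. The factorization method compensates for this with stopping times. We record instead a coarse history of the deformation. This costs $o(n)$ entropy over $n$ steps, and synchronizes all exponents at all times.
\item The future of $x$ then predicts which leaf contains $f^tx'$. Hence the itinerary of $x'$ has no more entropy than the motion along a single leaf. This inequality replaces the drift argument.
\item Leaves through a common point which separate at a polynomial rate would violate the inequality. This gives Theorem~\ref{t.A}.
\item For an analytic expanding map, the shape of a leaf in the algebraic model is then a function of the remote future, hence of the remote past. This forces it to be a subgroup. If its orbit were not closed, long pieces of it would again produce too much entropy.
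\end{itemize}

The use of a maximal lamination, and the linearization of its space of leaves, come from \cite{EM,BEFR}. Proposition~\ref{p.parallel} plays the role of the inert subspaces of \cite{EM}. Lyapunov norms are used to compare orbits in \cite{CS} as well. Zooming by the chain rule follows \cite{HS}, and Proposition~\ref{p.entropy} is in the spirit of Hochman's inverse theorem \cite{Ho}. Theorem~\ref{t.A} might also be approached by checking QNI in \cite{BEFR}. The last step above concerns the integrable case, where QNI fails.

\subsection{Structure of the paper}
Section~\ref{s.prelim} fixes a partition and proves the zooming lemma. Section~\ref{s.normal} builds the quotient measures, and Section~\ref{s.sync} proves the entropy inequality. Theorems~\ref{t.A} and~\ref{t.B} are proved in Sections~\ref{s.A} and~\ref{s.B}, and the corollaries in Section~\ref{s.cor}.

\section{Non-uniformly expanding endomorphisms}\label{s.prelim}

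From now on $f$ and $\mu$ are as in Theorem~\ref{t.A}. The letters $c,C$ denote positive constants whose values may change.

\subsection{Inverse limit}
The manifold $W(x)$ consists of the orbits $y$ such that $d(x_{-n},y_{-n})\to0$ exponentially fast; see \cite{QXZ}. For a measurable partition $\zeta$ of $X$, we write $\zeta(x)$ for the atom of $x$ and $\mu^\zeta_x$ for its conditional measure. Given a finite partition $P$ of $M$, let $P_a^b$ be the partition of $X$ by the atoms containing $x_t$ for $a\le t<b$. The \emph{past} and the \emph{future} are
\[
\xi=P_{-\infty}^0,\qquad \cF=P_0^{\infty}.
\]

\begin{lemma}\label{l.partition}
There are $P$, of arbitrarily small diameter, and $c>0$ such that for almost every $x$:
\begin{enumerate}
\item $\xi(x)$ is a relatively compact neighborhood of $x$ in $W(x)$;
\item $\pi(P_0^n(x))\subset M$ and $(\xi\vee P_0^n)(x)\subset W(x)$ have diameter at most $C(x)e^{-cn}$.
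\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k$ and $\eps$ with $\int\log(\|(Df^k)^{-1}\|+\eps)\,d\mu<0$. If $P$ is fine enough, points with the same itinerary during $k+1$ steps satisfy
\[
d(p,q)\le(\|Df^k(p)^{-1}\|+\eps)\,d(f^kp,f^kq).
\]
Apply Birkhoff's theorem along a suitable residue class modulo $k$, forward and backward in time. This gives (2), and shows that $f^{-n}(\xi(x))$ lies in the local unstable manifold of $f^{-n}x$ for large $n$. If $P$ is built from balls of generic radii, then $\sum_n\mu\{d(\cdot,\partial P)<e^{-c'n}\}<\infty$ for every $c'>0$. By Borel--Cantelli, $\xi(x)$ contains a neighborhood of $x$.
\end{proof}

We fix such a $P$. Modulo null sets, $\cF$ is the partition into fibers of $\pi$, and $X$ embeds in the compact space $P^\Z$. Convergence in law always refers to the topology of $P^\Z$. The atoms $(f^n\xi)(x)$ increase to $W(x)$.

\begin{definition}\label{d.gibbs}
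An \emph{invariant family} is a measurable assignment of connected, injectively immersed $C^\infty$ submanifolds $\cV(x)\subset W(x)$, with $x\in\cV(x)$ and $f(\cV(x))=\cV(fx)$. Let $\eta$ be the partition according to the pair $(\xi(x),\cV(x))$. The family is a \emph{Gibbs lamination} if almost every $\mu_x^\eta$ is absolutely continuous with respect to the volume of $\cV(x)$.
\end{definition}

We say that a partition $\zeta$ finer than $\xi$ is \emph{increasing} if $f^{-1}\zeta=\zeta\vee P_0^1$. Both $\xi$ and $\eta$ are increasing.

\subsection{Entropy and zooming}
We write $H$ for entropy and $I$ for mutual information.

\begin{notation}
Our random variables depend on an integer $n\to\infty$, which is often omitted. An event holds \emph{with high probability} if its probability tends to $1$. A random quantity is $O(a_n)$ if its quotient by $a_n$ is tight, and $o(a_n)$ if this quotient tends to $0$ in probability. \emph{Copies of $x$ over} a random variable $\cG$ are variables which, together with $x$, are independent and identically distributed conditionally on $\cG$.
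\end{notation}

The following consequence of Lusin's theorem is used whenever we pass to a limit. Suppose that each $x^j$ has law $\mu$ and that $(x^1,\dots,x^J)$ converges in law to $(p^1,\dots,p^J)$. Then, for any measurable map $\varphi$ from $X$ to a separable metric space,
\begin{equation}\label{e.lusin}
(x^j,\varphi(x^j))_{j\le J}\longrightarrow(p^j,\varphi(p^j))_{j\le J}\quad\text{in law.}
\end{equation}

The next lemma says that a sublinear amount of information is invisible at some scale.

\begin{lemma}[Zooming]\label{l.zoom}
Let $\zeta$ be increasing, let $x$ have law $\mu$, and let $Z$ be a random variable with $I(x;Z\mid\zeta\vee P_0^a)=o(n)$, where $a=a_n\ge0$. Given $\delta>0$, there are integers $s=s_n\in[a,a+\delta n]$ with the following property. If $x^1,\dots,x^J$ are copies of $x$ over $(\zeta\vee P_0^s,Z)$, then $(f^sx,f^sx^1,\dots,f^sx^J)$ converges in law to a point of law $\mu$ together with $J$ copies of it over $\zeta$.

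The same holds with $f^{-1}$, $\cF$ and $P_{-s}^0$ in place of $f$, $\zeta$ and $P_0^s$.
\end{lemma}

\begin{proof}
By the chain rule, for every $\ell$,
\[
\sum_{s\ge a}I(P_s^{s+\ell};Z\mid\zeta\vee P_0^s)\le\ell\, I(x;Z\mid\zeta\vee P_0^a).
\]
So we can choose $\ell\to\infty$ slowly, and $s\in[a,a+\delta n]$, such that the term of index $s$ tends to $0$. Recall that $\zeta\vee P_0^s=f^{-s}\zeta$. By Pinsker's inequality, the conditional laws of $P_0^\ell(f^sx)$ given $(\zeta(f^sx),Z)$ and given $\zeta(f^sx)$ are at total variation distance $o(1)$. The points $f^sx^j$ all have the same past, so the claim follows. The backward version has the same proof.
\end{proof}

\section{Normal forms and leaf-wise quotient measures}\label{s.normal}

\subsection{Normal forms}
Let $\lambda_1\ge\dots\ge\lambda_d>0$ be the exponents of $\mu$. Give the $j$-th coordinate of $\R^d$ the weight $\lambda_j$, and let $\Delta=\operatorname{diag}(e^{\lambda_j})$. A polynomial map of $\R^d$ is \emph{subresonant} if its $j$-th component involves only monomials of weight at most $\lambda_j$, constants included. It is \emph{homogeneous} if it commutes with $\Delta$. The subresonant automorphisms form a Lie group. Each element $g$ has constant Jacobian, equal to that of its homogeneous \emph{leading part}
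\[
\gr g=\lim_{n\to+\infty}\Delta^{-n}g\Delta^n .
\]

\begin{proposition}\label{p.normal}
On an invariant set of full measure there is a measurable family of $C^\infty$ diffeomorphisms $\cR_x\colon W(x)\to\R^d$, with $\cR_x(x)=0$, such that:
\begin{enumerate}
\item $F^n_x:=\cR_{f^nx}\circ f^n\circ\cR_x^{-1}=\Delta^nB^n_x$, where $B_x^n$ is homogeneous and the coefficients of $(B_x^n)^{\pm1}$ are at most $e^{o(|n|)}$ as $n\to\pm\infty$;
\item $\cR_y\cR_x^{-1}$ is subresonant for $y\in W(x)$;
\item $\cR_x$ is analytic if $f$ is.
\end{enumerate}
\end{proposition}

\begin{proof}
We use \cite[Theorem 2.3 and Corollary 2.4]{KS1}: over an invertible ergodic base, a measurable family of $C^\infty$ germs with negative exponents and tempered $C^k$ norms is conjugate, by tempered $C^\infty$ charts, to a family of subresonant polynomials. Apply this to the inverse branches of $f$, and extend the charts to $W(x)$ by the dynamics.

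The cocycle induced on polynomials of weight at most $\lambda_1$ is block triangular with tempered entries. Its diagonal blocks are symmetric products of Oseledets blocks of $Df$. So it has a tempered Oseledets splitting, compatible with products. Replacing each coordinate by its component of pure weight gives (1).

Fix an integer $k>\lambda_1/\lambda_d$. We have $\cR_y\cR_x^{-1}=\Delta^n\Psi_n\Delta^{-n}$, where $\Psi_n$ has $C^k$ norm $e^{o(n)}$ on a ball of radius $e^{-o(n)}$. Letting $n\to+\infty$, every derivative of order at most $k$ and weight greater than $\lambda_j$ of the $j$-th component vanishes identically. This is (2).

For (3), let $T_n$ be the Taylor polynomial of order $k$ of $\cR_{f^{-n}x}$ in an analytic chart. Near $x$ we have $\cR_x=\lim F^n_{f^{-n}x}\circ T_n\circ f^{-n}$. On a small complex ball, consecutive terms differ by at most $e^{n(\lambda_1-(k+1)\lambda_d)+o(n)}$. So $\cR_x$ is analytic near $x$, and everywhere by invariance and recurrence.
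\end{proof}

We recall that an invariant measurable subbundle of a cocycle is the sum of its intersections with the Oseledets spaces.

\begin{lemma}\label{l.flat}
For any invariant family $\cV$, the charts can be chosen so that $\cR_x(\cV(x))$ is a fixed coordinate subspace $T$. If $\cV$ is a Gibbs lamination, then in this chart $\mu_x^\eta$ is normalized Lebesgue measure on $\xi(x)\cap\cV(x)$.
\end{lemma}

\begin{proof}
After an orthogonal change in each Oseledets space, the tangent space of $\cR_x(\cV(x))$ at $0$ is a coordinate subspace $T$. We have
\[
\Delta^{-n}\cR_x(\cV(x))=B^n_{f^{-n}x}\,\cR_{f^{-n}x}(\cV(f^{-n}x)).
\]
Let $n$ run over the returns to a set on which the local leaves have bounded $C^k$ geometry. The right side then contains the graph of a map $T\to T^\perp$ of $C^k$ norm $e^{o(|n|)}$, over a ball of radius $e^{-o(|n|)}$. Letting $n\to+\infty$ as in the previous proof, $\cR_x(\cV(x))$ is the entire graph of a subresonant polynomial $\phi_x$. Letting $n\to-\infty$, the terms of lower weight vanish, so $\phi_x$ is homogeneous. Its coefficients are tempered, by invariance. Compose $\cR_x$ with $(u,u')\mapsto(u,u'-\phi_x(u))$.

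Let $\tau(x)$ be the total variation distance between $\mu_x^\eta$ and normalized Lebesgue measure on $\xi(x)\cap\cV(x)$. Since $F_x^n|_T$ has constant Jacobian, $\tau(f^nx)$ is the same distance for the atom $(\eta\vee P_0^n)(x)$. These atoms shrink to $x$. The martingale theorem, applied to the density of $\mu^\eta_x$, gives $\tau(f^nx)\to0$. Hence $\tau=0$ by invariance of $\mu$.
\end{proof}

\emph{From now on $\cU$ is a Gibbs lamination of maximal dimension among those containing $\cV$.} The partition $\eta$, the subspace $T$ and the charts refer to $\cU$. We identify $\eta(x)$ with $\xi(x)\cap\cU(x)$. Put $\chi=H(P_0^1\mid\eta)$, so that
\begin{equation}\label{e.chi}
H(P_a^b\mid\eta\vee P_0^a)=(b-a)\chi\qquad(0\le a\le b).
\end{equation}

\subsection{The space of leaves}
Let $G$ be the group of subresonant automorphisms whose leading part preserves $T$. The next lemma is a case of Ledrappier's invariance principle \cite{Le}. We give a proof that needs no integrability.

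\begin{lemma}\label{l.charts}
There is a measurable family of charts $\bar\cR_x\colon W(x)\to\R^d$, depending only on $\xi(x)$, with $\bar\cR_x\cR_x^{-1}\in G$.
\end{lemma}

\begin{proof}
Choose measurably a point $x^*$ in each atom $\xi(x)$. Put $g_x=\cR_{x^*}\cR_x^{-1}$ and $Y(x)=(\gr g_x)(T)$. We regard $Y(x)$ as a point of a Grassmannian, through the space of polynomials of weight at most $\lambda_1$ vanishing on it. Then $Y(f^sx)=b^s_xY(x)$, where
\[
b^s_x=(\gr g_{f^sx})\,B_x^s\,(\gr g_x)^{-1}=\Delta^{-s}\gr\big(\cR_{(f^sx)^*}f^s\cR_{x^*}^{-1}\big)
\]
depends only on $(\xi\vee P_0^s)(x)$. Choose $\kappa_n\to\infty$ with $\kappa_n=o(n)$ such that, uniformly in $s\le n$, the map $b^s_x$ is $e^{\kappa_n}$-Lipschitz on the Grassmannian with high probability.

Let $Z$ record $Y(x)$ with precision $e^{-2\kappa_n}$, so that $H(Z)=o(n)$. For the time $s$ and a copy $x'$ given by Lemma~\ref{l.zoom} with $\zeta=\xi$, the distance from $Y(f^sx)$ to $Y(f^sx')$ is $o(1)$. By \eqref{e.lusin}, $Y$ takes the same value at two copies over $\xi$, so it is $\xi$-measurable. Compose $\cR_{x^*}$ with a $\xi$-measurable homogeneous map taking $Y(x)$ to $T$.
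\end{proof}

Let $\cH$ be the vector space of polynomial maps $\phi\colon T\to T^\perp$ each of whose components has weight strictly smaller than the corresponding coordinate. If $g\in G$ and $\phi\in\cH$, the $T$-component of $u\mapsto g(u,\phi(u))$ is a subresonant automorphism of $T$ whose leading part does not depend on $\phi$. Consequently $G$ permutes the graphs of elements of $\cH$, by a polynomial action on $\cH$. Moreover $g$ multiplies the measure $du$ on these graphs by a constant independent of $\phi$.

The map $\Delta$ acts diagonally on $\cH$, with positive weights at most $\lambda_1$. Since $\Delta^{-n}g\Delta^n$ converges, each $g\in G$ acts subresonantly for these weights. Embed $\cH$ as a closed subset of a vector space $V$, by means of all non-constant monomials of weight at most $\lambda_1$. The action of $G$ extends to an affine action on $V$. Let $w_1>\dots>w_m>0$ be the weights occurring in $V$, and let $V^i$ be spanned by the coordinates of weight at least $w_i$. The linear part of the action preserves the flag
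\[
0=V^0\subset V^1\subset\dots\subset V^m=V.
\]

In the chart $\bar\cR_x$, the leaf $\cU(x)$ is the graph of a point $\sigma(x)\in\cH\subset V$. Thus $\eta=\xi\vee\sigma$. The map $\bar\cR_{f^nx}f^n\bar\cR_x^{-1}$ belongs to $G$, and for $n\geq 0$ it depends only on $(\xi\vee P_0^n)(x)$. Let $\Lambda^n_x$ be the linear part of its action on $V$. Then
\begin{equation}\label{e.cocycle}
\sigma(f^ny)-\sigma(f^nx)=\Lambda_x^n\big(\sigma(y)-\sigma(x)\big)\qquad\text{for }y\in(\xi\vee P_0^n)(x).
\end{equation}

The cocycle $\Lambda$ is measurably conjugate to the action of $\Delta^nB^n_x$ on $V$. So there is an invariant splitting $V=E_1(x)\oplus\dots\oplus E_m(x)$, with $V^i=\bigoplus_{j\le i}E_j(x)$. For $x$ of law $\mu$, uniformly in $|t|\le Cn$, the map $\Lambda_x^t$ multiplies the norms of the vectors of $E_j(x)$ by $e^{tw_j+o(n)}$. For each $\eps>0$ there are also measurable Euclidean \emph{Lyapunov norms} $\|\cdot\|_x$, making the splitting orthogonal, with
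\begin{equation}\label{e.lyap}
e^{w_j-\eps}\|v\|_x\le\|\Lambda^1_xv\|_{fx}\le e^{w_j+\eps}\|v\|_x\qquad(v\in E_j(x)).
\end{equation}

\subsection{Basic moves of quotient measures}
The conditional measures of $\mu$ on the atoms $(f^n\xi)(x)$ patch together to a Radon measure on $W(x)$, defined up to a factor. Describe a point of $W(x)$, in the chart $\bar\cR_x$, by its leaf $\phi\in\cH$ and its coordinate $u\in T$. By Lemma~\ref{l.flat} and the remark on Jacobians above, this measure becomes a product $\theta_x\times du$. The \emph{quotient measure} $\theta_x$ is a Radon measure on $\cH\subset V$, which depends only on $\xi(x)$.

For $0\le i\le m$, consider the increasing partition
\[
\xi^i=\xi\vee(\sigma\bmod V^i),
\]
so that $\xi^0=\eta$ and $\xi^m=\xi$. Disintegrate $\theta_x$ along the cosets of $V^i$. Let $\nu^i_x$ be the conditional measure on $\sigma(x)+V^i$, translated by $-\sigma(x)$. Almost surely $0$ lies in its support, and we normalize it by $\int(1-|v|)^+d\nu_x^i=1$. Let $L^i_x$ be the linear span of its support. We write $\nu\propto\nu'$ for proportional measures, and $\nu\cong\nu'$ if $g_*\nu\propto\nu'$ for some $g\in GL(V)$.

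\begin{lemma}\label{l.moves}
On a set of full measure:
\begin{enumerate}
\item $\nu^i_{f^nx}\propto(\Lambda_x^n)_*\nu^i_x$, and hence $L^i_x=\bigoplus_j(L_x^i\cap E_j(x))$;
\item if $y\in\xi^i(x)$, then $\nu^i_y$ is proportional to the translate of $\nu_x^i$ by $\sigma(x)-\sigma(y)$; in particular $\nu^i$ is $\eta$-measurable;
\item the support of the law of $\sigma(y)-\sigma(x)$, for $y$ distributed as $\mu_x^{\xi^i}$, spans $L_x^i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (2) follow from the construction. The law in (3) is absolutely continuous with respect to $\nu_x^i$. It is equivalent to $\nu^i_x$ near $0$, because $\xi(x)$ is a neighborhood of $x$. Let $r(x)$ be the infimum of the radii of the balls about $0$ in which the support of $\nu_x^i$ spans $L_x^i$. Since $\Lambda_x^{-n}$ contracts, $r(f^{-n}x)\to0$ in probability. Hence $r=0$.
\end{proof}

\subsection{Absence of extra invariance}
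This is the only place where we use that $\cU$ is maximal.

\begin{proposition}\label{p.countable}
For almost every $x$, there are only countably many $v\in L_x^i$ such that the translate $\nu'$ of $\nu^i_x$ by $-v$ satisfies $\nu'\cong\nu_x^i$.
\end{proposition}

\begin{proof}
The affine automorphisms of $L_x^i$ which preserve $\nu_x^i$ up to a factor form a closed group. The vectors $v$ in the statement form the orbit of $0$ under this group. Its Lie algebra $\mathfrak g_x$ consists of affine vector fields, and it suffices to show that they all vanish at $0$. Suppose not; by ergodicity this then fails almost everywhere.

The spaces $\mathfrak g_x$ form an invariant subbundle, so they split according to Lyapunov exponents. The exponents on $V$ are positive. Hence $\mathfrak g_x$ contains a field of pure positive exponent which does not vanish at $0$. The linear part of such a field maps $L_x^i\cap V^j$ into $V^{j-1}$ for every $j$. The fields of $\mathfrak g_x$ with this last property generate a unipotent group. As a group acting on $\sigma(x)+L^i_x$, it depends only on $\xi^i(x)$. Its orbits are closed algebraic sets, and the orbit $O(x)\subset\cH$ of $\sigma(x)$ has positive dimension. The conditional measures of $\theta_x$ on these orbits are quasi-invariant under the group, hence equivalent to volume.

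Consider the polynomial map $O(x)\times T\to\R^d$ given by $(\phi,u)\mapsto(u,\phi(u))$. The conditional measure of $\mu$ given $\xi$ and $O$ is the image of an absolutely continuous measure on $O(x)\times T$. The map is injective on a set of full measure for the latter, since a point determines its leaf. So it is an immersion almost everywhere. Let $Y(x)\subset W(x)$ be the Zariski closure of its image. It is irreducible, contains $\cU(x)$, and has dimension $\dim O(x)+\dim T$. The conditional measure is absolutely continuous on $Y(x)$, so $x$ is almost surely a regular point of it.

The components through $x$ of the regular parts of $Y(x)$ form an invariant family. By Lemma~\ref{l.flat} they are algebraic, so they equal $Y(x)$ by irreducibility. The conditional measures given $\xi$ and $Y$ are averages of absolutely continuous measures. Thus $Y$ is a Gibbs lamination larger than $\cU$, a contradiction.
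\end{proof}

We shall always use this together with the following entropy bound.

\begin{lemma}\label{l.atomic}
Let $q$ have law $\mu$, and let $\cG$ be a random variable such that the conditional law of $\eta(q)$ given $\cG$ is almost surely purely atomic. Then $H(P_0^\ell(q)\mid\cG)\le\ell\chi+o(\ell)$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Enumerating the atoms, we find an integer variable $k\ge0$ such that $(\cG,k)$ determines $\eta(q)$. Condition on $\min(k,K)$. By \eqref{e.chi}, for every $K$,
\[
H(P_0^\ell(q)\mid\cG)\le\log(K+1)+\ell\chi+\ell\,\mathbb P(k\ge K)\log\#P.\qedhere
\]
\end{proof}

\section{Coupling and synchronization}\label{s.sync}

We say that level $i$ is \emph{parallel} if each of the spaces $L_x^i\cap E_j(x)$ is $\eta$-measurable. Level $0$ is parallel, since $L^0_x=0$. We show that a parallel level yields an entropy inequality, and that this inequality makes the next level parallel.

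\subsection{Synchronization of the cocycle}
Given a partition $\cC_n$, a \emph{synchronized pair} is a pair $(x,x')$ of random points, each of law $\mu$, which lie in the same atom of $\eta\vee\cC_n$.

\begin{lemma}\label{l.code}
Assume that level $i$ is parallel and let $0<\eps<1$. There are finite partitions $\cC_n$ with $H(\cC_n)\le C\eps n+o(n)$, where $C$ does not depend on $\eps$, and with the following property. Let $(x,x')$ be a synchronized pair, and let $t\in[0,n]$ be a random time independent of it. Then every limit in law $(p,q)$ of $(f^tx,f^tx')$ satisfies $\nu_p^i\cong\nu_q^i$ almost surely.
\end{lemma}

\begin{proof}
Identify each $L_x^i\cap E_j(x)$ with a fixed space by an $\eta$-measurable basis. Let $\mathcal N$ be the set of tuples of Euclidean norms on these spaces, with the distance $\sup|\log(\text{ratio of the norms})|$. This metric space is proper and homogeneous. Fix an enumerated maximal $1$-separated subset of it, which we call the net. With the norms of \eqref{e.lyap}, put
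\[
\mathfrak q_t(x)=\big(e^{-tw_j}\|\Lambda_x^t\,\cdot\,\|_{f^tx}\big)_j\in\mathcal N .
\]
Consecutive terms are at distance at most $\eps$.

At each time $t\le n$ which is a multiple of $\lfloor1/\eps\rfloor$, record a point of the net closest to $\mathfrak q_t(x)$. Consecutive records are at distance at most $3$, so each record leaves boundedly many choices for the next. Let $\cC_n$ be the partition by the sequence of records, except that we gather in a single atom all $x$ whose first record is not among the first $n$ points of the net. The measure of this atom tends to $0$, and $H(\cC_n)\le\log(n+1)+C\eps n+C$.

Outside the exceptional atom, $\mathfrak q_t(x)$ and $\mathfrak q_t(x')$ are at distance at most $4$ for all $t\le n$. Hence
\[
g=\Lambda^t_{x'}(\Lambda^t_x)^{-1}\colon L^i_{f^tx}\to L^i_{f^tx'}
\]
is $e^4$-bi-Lipschitz for the Lyapunov norms. Since $\nu_x^i=\nu^i_{x'}$, it carries $\nu^i_{f^tx}$ to a multiple of $\nu^i_{f^tx'}$. Extend $g$ to $V$ by an isometry between the orthogonal complements. The points $f^tx$ and $f^tx'$ have law $\mu$, so $g$ is tight in $GL(V)$. Now pass to the limit, using \eqref{e.lusin}.
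\end{proof}

\subsection{The entropy inequality}

\begin{proposition}\label{p.entropy}
Assume that level $i$ is parallel. Let $\delta>0$ and $b=\lceil(1+\delta)n\rceil$. There are finite partitions $\cC_n$ with $H(\cC_n)=o(n)$ such that, uniformly over all synchronized pairs $(x,x')$:
\begin{enumerate}
\item if $i<m$, then $H\big(P_0^n(x')\mid(\xi^{i+1}\vee P_0^b)(x)\big)\le n\chi+o(n)$;
\item if $i=m$, then $H\big(P_a^n(x')\mid\cF(x)\big)\le(n-a)\chi+o(n)$, uniformly in $0\le a\le n$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to prove the two estimates for the partitions of Lemma~\ref{l.code} with $\eps$ fixed, and then to let $\eps\to0$ slowly with $n$. Write $\cG$ for the conditioning variable, and put $a=0$ in case (1). Suppose that, for some $\beta>0$ and along some sequence of pairs,
\[
H(P_a^n(x')\mid\cG)\ge(n-a)\chi+\beta n.
\]
In particular $n-a\ge cn$. Let $t$ be uniform in $[a,n)$ and independent of the pair. Let $(y,y')$ be a copy of $(x,x')$ over $\cG'=(t,\cG,P_a^t(x'))$. Along a subsequence,
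\[
(f^tx,f^tx',f^ty,f^ty')\longrightarrow(p,q,\bar p,\bar q)\quad\text{in law.}
\]

\emph{A lower bound.} For fixed $\ell$, the chain rule gives
\[
H(P_0^\ell(f^ty')\mid\cG')=\frac1{n-a}\sum_{r=a}^{n-1}H\big(P_r^{r+\ell}(x')\mid\cG,P_a^r(x')\big)\ge\ell(\chi+\beta)-o(1).
\]
Given $\cG'$, the point $y'$ is independent of $x'$. So the left side is at most $H(P_0^\ell(f^ty')\mid P_{-k}^k(f^tx'))$ for every $k$. Letting $n$ and then $k$ tend to infinity, we get
\begin{equation}\label{e.lower}
H(P_0^\ell(\bar q)\mid q)\ge\ell(\chi+\beta)\quad\text{for all }\ell.
\end{equation}

\emph{An upper bound.} The itineraries of $x$ and $y$ agree on $(-\infty,b)$ in case (1), and on $[0,\infty)$ in case (2). Hence $p=\bar p$. Lemma~\ref{l.code} gives $\nu_q^i\cong\nu_p^i\cong\nu_{\bar q}^i$.

We claim that $\bar q\in\xi^i(q)$. The itineraries of $x'$ and $y'$ agree on $[a,t)$, and $t-a\to\infty$ in probability. So $q$ and $\bar q$ have the same past, which proves the claim in case (2). In case (1), let
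\[
v=\sigma(y)-\sigma(x)=\sigma(y')-\sigma(x')\in V^{i+1}.
\]
By \eqref{e.cocycle} we have $\Lambda_x^bv=O(1)$, so $v$ has size at most $e^{-bw_{i+1}+o(n)}$ modulo $V^i$. Therefore $\sigma(f^ty')-\sigma(f^tx')=\Lambda^t_{x'}v$ has size at most $e^{-\delta nw_{i+1}+o(n)}$ modulo $V^i$. The claim follows from \eqref{e.lusin}.

By Lemma~\ref{l.moves}(2) and Proposition~\ref{p.countable}, given $q$ there are only countably many possibilities for $\eta(\bar q)$. Lemma~\ref{l.atomic} now contradicts \eqref{e.lower}.
\end{proof}

\subsection{Invariance of the splitting along leaves}
If the splitting varied along a leaf, the itinerary of $x'$ would reveal finer information about the leaf than that of $x$. The entropy inequality forbids this.

\begin{proposition}\label{p.parallel}
Every level is parallel.
\end{proposition}

\begin{proof}
Assume that level $i<m$ is parallel, and write $L=L^{i+1}$. Fix $\delta>0$ such that $(1+2\delta)w_j<w_l$ whenever $l<j$. Take $b$ and $\cC_n$ from Proposition~\ref{p.entropy}. Let $x$ have law $\mu$, let $x'$ be a copy of it over $\eta\vee\cC_n$, and put $Z=P_0^n(x')$. By \eqref{e.chi},
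\[
H(Z\mid x)=H(P_0^n\mid\eta\vee\cC_n)\ge n\chi-o(n).
\]
So Proposition~\ref{p.entropy}(1) gives $I(x;Z\mid\xi^{i+1}\vee P_0^b)=o(n)$. Let $s\in[b,b+\delta n]$ be given by Lemma~\ref{l.zoom} with $\zeta=\xi^{i+1}$.

Take copies $(y_k,y_k')$, $k\le J$, of $(x,x')$ over $((\xi^{i+1}\vee P_0^s)(x),Z)$, and put
\[
v_k=\sigma(y_k)-\sigma(x)=\sigma(y_k')-\sigma(x')\in L_x.
\]
As $y_k'\in(\xi\vee P_0^n)(x')$, we have $\Lambda^n_{x'}v_k=O(1)$. On the other hand, $\Lambda_x^sv_k=\sigma(f^sy_k)-\sigma(f^sx)$. These vectors converge in law, jointly with $f^sx\to p$, to independent samples of the law of Lemma~\ref{l.moves}(3) at $p$. Such samples span $L_p$ with probability as close to $1$ as we wish, if $J$ is large. Hence
\[
\big\|\Lambda^n_{x'}(\Lambda_x^s)^{-1}|_{L_{f^sx}}\big\|=O(1).
\]

Let $\Phi_j(x)=L_x\cap E_j(x)$. A unit vector $v\in\Phi_j(x)$ thus satisfies $|\Lambda_{x'}^nv|\le e^{sw_j+o(n)}$. For $l<j$, its component in $E_l(x')$ is therefore at most $e^{sw_j-nw_l+o(n)}$, which is exponentially small by the choice of $\delta$. For $l>j$ this component is zero, since $v\in V^j$. As $L_x=L_{x'}$, the spaces $\Phi_j(x)$ and $\Phi_j(x')$ are $e^{-cn}$-close with high probability. Equivalently, after reducing $c$, the space $\Phi_j(x)$ is $e^{-cn}$-close to a function of $(\eta\vee\cC_n)(x)$ with high probability.

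Apply Lemma~\ref{l.zoom} again, now with $\zeta=\eta$ and $Z=\cC_n$. We get a time $r\le\delta'n$ and a copy $x''$ of $x$ over $\eta\vee\cC_n\vee P_0^r$. The same map $\Lambda_x^r$ sends $\Phi_j(x)$ to $\Phi_j(f^rx)$ and $\Phi_j(x'')$ to $\Phi_j(f^rx'')$. These images are at distance at most $e^{Cr-cn+o(n)}$, which is $o(1)$ for small $\delta'$. In the limit, $\Phi_j$ takes the same value at two copies over $\eta$. So level $i+1$ is parallel.
\end{proof}

\section{Independence of the past}\label{s.A}

We now prove Theorem~\ref{t.A}. We may assume that $0<\dim T<d$. For $x,y$ in the same fiber of $\pi$, consider the germ at $0\in\R^d$
\[
\Psi_{x,y}=\cR_y\circ(\pi|_{W(y)})^{-1}\circ\pi\circ\cR_x^{-1},
\]
and let $\psi_{x,y}$ be the $T^\perp$-component of its restriction to $T$. Fix $k\ge1$. We must show that the $k$-jet of $\psi_{x,y}$ vanishes when $y$ is a copy of $x$ over $\cF$. We shall choose a large integer $D$, then a small $\delta$, then a small $\delta'$. Let $J$ be the dimension of the space of polynomials on $T$ of weight at most $D\lambda_1$.

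\subsection{Marking points on a leaf}
Take the partitions $\cC_n$ of Proposition~\ref{p.entropy}(2), which applies by Proposition~\ref{p.parallel}. Lemma~\ref{l.zoom}, with $\zeta=\eta$ and $Z=\cC_n$, gives a time $s\in[\delta n,2\delta n]$. Let $x^1,\dots,x^J$ be copies of $x$ over $\eta\vee\cC_n\vee P_0^s$. Each $x^j$ shares $P_0^s$ with $x$. So Proposition~\ref{p.entropy}(2) and \eqref{e.chi} give
\[
H(P_0^n(x^j)\mid\cF(x))\le(n-s)\chi+o(n),\qquad H(P_0^n(x^j)\mid x)\ge(n-s)\chi-o(n).
\]
The $x^j$ are independent given $x$. Hence $Z'=(P_0^n(x^j))_{j\le J}$ satisfies
\[
I(x;Z'\mid\cF)=o(n).
\]
The backward form of Lemma~\ref{l.zoom} gives a time $r\le\delta'n$. Let $(y,y^1,\dots,y^J)$ be a copy of $(x,x^1,\dots,x^J)$ over $(P_{-r}^\infty(x),Z')$. Then $(f^{-r}x,f^{-r}y)$ converges in law to a point of law $\mu$ and a copy of it over $\cF$.

\subsection{Interpolation}
Write $\cR_x(x^j)=u_j\in T$. By Lemma~\ref{l.partition}, $|u_j|=O(e^{-cs})$, the point $y^j\in\cU(y)$ is within $O(e^{-cs})$ of $y$, and $d(\pi x^j,\pi y^j)=O(e^{-cn})$. The size of the domain of $\Psi_{x,y}$ and its $C^{D+1}$ norm are controlled by measurable functions of $x$ and of $y$. Hence $\psi_{x,y}(u_j)=O(e^{-cn})$. The Taylor polynomial $Q$ of degree $D$ of $\psi_{x,y}$ therefore satisfies
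\[
Q(u_j)=O(e^{-cn}+e^{-cDs})=O(e^{-cDs}),
\]
provided that $2\delta D\le1$.

The components of $Q\circ(F_x^s|_T)^{-1}$ have weight at most $D\lambda_1$. By the choice of $s$, the points $F_x^s(u_j)$ converge in law to $J$ points of $T$ which are conditionally independent, with absolutely continuous laws. Almost surely, no nonzero polynomial of weight at most $D\lambda_1$ vanishes at all these limit points. So the coefficients of $Q\circ(F_x^s|_T)^{-1}$ are $O(e^{-cDs})$.

The map $F^s_x$ fixes $0$ and has coefficients $O(e^{Cs})$, where $c$ and $C$ do not depend on $D$. Composing with it, the $k$-jet of $\psi_{x,y}$ is $O(e^{Cks-cDs})$. We choose $D$ so that this is $O(e^{-s})$.

\subsection{End of the proof of Theorem~\ref{t.A}}
The points $f^{-r}x$ and $f^{-r}y$ lie in the same fiber, and
\[
\Psi_{f^{-r}x,f^{-r}y}=F_y^{-r}\circ\Psi_{x,y}\circ(F_x^{-r})^{-1}.
\]
The outer maps preserve $T$ and have coefficients $O(e^{Cr})$. So the $k$-jet of $\psi_{f^{-r}x,f^{-r}y}$ is $O(e^{C_kr-s})$ for some constant $C_k$. This is $o(1)$ if $C_k\delta'<\delta$.

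This jet is a continuous function of the $k$-jets of the charts at the two points, which are measurable functions on $X$. By \eqref{e.lusin}, it vanishes for the limit pair. As $k$ is arbitrary, we have tangency to infinite order. If $f$ is analytic, so are the charts, and then $\psi_{x,y}=0$. \qed

\section{Compactness of the leaves}\label{s.B}

We now assume the hypotheses of Theorem~\ref{t.B}. The group $N$ acts on $X$ on the right by
\[
h\big((xg)_n\big)=h(x_n)\,A^n(g)\qquad(n\in\Z).
\]
The map $g\mapsto xg$ is a homeomorphism from $N$ onto $W(x)$, and $f(xg)=f(x)A(g)$. Let $B_r\subset N$ be the image under $\exp$ of the ball of radius $r$. By uniform expansion, there is $R$ with $\xi(x)\subset xB_R$ for all $x$. We abbreviate $\nu=\nu^m$ and $L=L^m$.

\subsection{Leaves are orbits of subgroups}
Define the \emph{shape} of the leaf of $x$ as the closed set $S(x)=\{g\in N:xg\in\cU(x)\}$.

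\begin{lemma}\label{l.subgroup}
The shape $S(x)$ is $\cF$-measurable, and $f^n\xi$-measurable for every $n$. It is almost surely a connected Lie subgroup of $N$.
\end{lemma}

\begin{proof}
If $\pi x=\pi y$, the map $xg\mapsto yg$ commutes with $\pi$, so it is an analytic diffeomorphism $W(x)\to W(y)$. The leaves are closed connected analytic submanifolds. By Theorem~\ref{t.A} and analytic continuation, $S(x)=S(y)$ for almost every such pair. Thus $S$ is $\cF$-measurable.

Since $S(x)=A^{-n}S(f^nx)$, the shape is $P_n^\infty$-measurable for every $n$. For a finite partition, the future and past tail $\sigma$-algebras coincide modulo null sets \cite{RS}. So $S$ is $f^n\xi$-measurable for every $n$.

By Lemma~\ref{l.flat}, for a dense set of $s\in S(x)$ we thus have both $S(xs)=S(x)$ and $\cU(xs)=\cU(x)$. This means that $s^{-1}S(x)=S(x)$. As $S(x)$ is closed, the same holds for all $s\in S(x)$. So $S(x)$ is a closed connected subgroup.
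\end{proof}

In particular, $\theta_x$-almost every leaf in $W(x)$ has the form $xvS(x)$ with $v\in N$.

Let $\Pol_D$ be the space of polynomials on $N$ of degree at most $D$, in exponential coordinates weighted by the lower central series. It is finite dimensional, and invariant under translations and automorphisms. So it defines a space of functions on each $W(x)$, which is independent of the base point and invariant under $f$.

\begin{lemma}\label{l.noncon}
Given $D$ and $\beta>0$, there are an integer $\ell$, a number $\rho\in(0,1)$ and an $\eta$-measurable set $K$ with $\mu(K)>1-\beta$, such that the following holds. For $x\in K$ and $Q\in\Pol_D$, the atoms of $\eta\vee P_0^\ell$ on which $|Q|\ge\rho\sup_{\eta(x)}|Q|$ have total $\mu_x^\eta$-measure at least $\rho$.
\end{lemma}

\begin{proof}
Fix a typical $x$. The supremum over $\eta(x)$ is a norm on the restrictions of $\Pol_D$ to $\cU(x)$. If $Q$ has norm $1$, it is nonzero at some typical point of $\eta(x)$. It is then bounded away from $0$ on a small atom of positive measure around this point. This condition is open in $Q$. Compactness of the unit sphere gives $\ell$ and $\rho$ depending on $\eta(x)$, and we make them uniform on a large set.
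\end{proof}

The following lemma is vacuous on a torus.

\begin{lemma}\label{l.normalizer}
For almost every $p$ and $\theta_p$-almost every leaf $pvS(p)$, the element $v$ normalizes $S(p)$.
\end{lemma}

\begin{proof}
Write $S=S(p)$, and let $pv$ be a copy of $p$ over $\xi$. By invariance it suffices to treat this $v$. Suppose that $v$ fails to normalize $S$ with positive probability. Then $s\mapsto s^{-1}vS$ is not constant on $S$. Right $S$-invariant polynomials separate the points of $N/S$, as one sees in Malcev coordinates \cite{CG}. So there are $D$ and an event of probability $2\beta>0$ on which we can choose such a polynomial $Q_0\in\Pol_D$, measurably in $(p,v)$, with $Q(s)=Q_0(s^{-1}v)$ non-constant on $S$. We work on this event.

Let $q=ps$ be a copy of $p$ over $f^n\eta$, independent of $v$ given $p$. Put $x=f^{-n}p$, $x'=f^{-n}q$ and $t=\lfloor(1-\eps)n\rfloor$. In the chart $\bar\cR_{f^tx'}$, the leaf $f^{t-n}(pvS)$ is the point
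\[
\sigma(f^tx')+\Lambda^t_{x'}(\Lambda^n_x)^{-1}\big(\sigma(pv)-\sigma(p)\big).
\]
Here $\sigma(pv)-\sigma(p)\in L_p$. By Proposition~\ref{p.parallel}, $L_x=L_{x'}$ has the same splitting at $x$ and at $x'$. So the second term is at most $e^{-\eps nw_m+o(n)}$. With high probability this leaf therefore meets $(f^tx')B_1$. Applying $f^{n-t}$, the coset $s^{-1}vS$ meets $A^{n-t}B_1$. Hence $|Q(s)|=O(e^{C\eps n})$, with $C$ independent of $\eps$.

On the other hand, with high probability $(f^n\eta)(p)$ contains $p(S\cap B_{e^{cn}})$. As $Q$ is not constant, its supremum over this atom is at least $e^{cn/2}$ with high probability. Take $K$ and $\rho$ from Lemma~\ref{l.noncon}. Our event meets $\{x\in K\}$ with probability at least $\beta$. There, with conditional probability at least $\rho$ given $(p,v)$, the value $|Q(s)|$ is at least $\rho$ times this supremum. For small $\eps$ this is a contradiction.
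\end{proof}

\subsection{Entropy of the ergodic components}
Let $\cE=\bigcap_nf^n\eta$ be the $\sigma$-algebra of sets saturated by whole leaves. It is $f$-invariant. Now that the leaves are algebraic, we can compare quotient measures along them with no synchronization.

\begin{lemma}\label{l.relative}
The entropy of $\mu$ relative to $\cE$ is at most $\chi$.
\end{lemma}

\begin{proof}
Fix a countable base of open sets $O\subset N$. Let $\Omega_O(p)\subset L_p$ be the set of $w$ such that $\sigma(p)+w$ is a leaf meeting $pO$. If $\Omega_O(p)$ is essentially bounded and has positive measure for $\nu_p$, let $b_O(p)$ be its barycenter. Otherwise put $b_O(p)=0$.

These vectors span $L_p$. Indeed, let $pvS$ be a typical leaf, equal to the graph of $\phi$. If $v_k\to v$ and $pv_kS$ is the graph of $\phi_k\in\cH$, then each point $pvs$ is the limit of the points $pv_ks$. Interpolating at finitely many such points gives $\phi_k\to\phi$. So, as $O$ shrinks to $v$, the barycenter $b_O(p)$ tends to the typical vector $\phi-\sigma(p)$.

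Let $q=ps$ lie in $(f^n\eta)(p)$. The map $g=\Lambda^n_{f^{-n}q}(\Lambda^n_{f^{-n}p})^{-1}$ carries $\nu_p$ to a multiple of $\nu_q$. It sends the vector that represents a leaf at $p$ to the vector that represents the same leaf at $q$. By Lemma~\ref{l.normalizer}, almost every leaf satisfies $pvS=qvS$. So it meets $pO$ if and only if it meets $qO$. Hence $g\,b_O(p)=b_O(q)$ for all $O$.

Write $\nu_p$ in the first basis of $L_p$ that can be extracted from the sequence $(b_O(p))$, and normalize it. The resulting measure is $f^n\eta$-measurable for every $n$, hence $\cE$-measurable. So a point $p$ and a copy $\bar p$ over $\xi\vee\cE$ satisfy $\nu_p\cong\nu_{\bar p}$. By Proposition~\ref{p.countable}, the law of $\eta$ given $\xi\vee\cE$ is purely atomic. The relative entropy equals $\frac1\ell H(P_0^\ell\mid\xi\vee\cE)$ for every $\ell$, and Lemma~\ref{l.atomic} concludes.
\end{proof}

\subsection{A closing lemma}
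By Lemma~\ref{l.relative}, a long piece of leaf returns very close to itself many times. We use these returns to approximate its direction by rational ones.

\begin{proposition}\label{p.closed}
For almost every $x$, the orbit $h(\pi x)S(x)$ is compact.
\end{proposition}

\begin{proof}
By ergodicity it suffices to prove this on a set of positive measure. We may assume that $k=\dim S\ge1$. Choose $D$ so that $\Pol_D$ contains the linear forms in exponential coordinates. Take $K,\ell,\rho$ from Lemma~\ref{l.noncon} with $\beta=1/4$, and define $\kappa>0$ by $e^{-2\ell\kappa}=1-\rho$. Let $b$ be a large integer and put $\eps=\kappa/4b$. Below, $n$ is a multiple of $\ell$, and $c,C$ do not depend on $b$.

Apply Lemma~\ref{l.relative} with the relative Shannon--McMillan--Breiman theorem, and Birkhoff's theorem. We find $r>0$, $n_0$ and a set $\Omega$ of positive measure such that for $y\in\Omega$ and $n\ge n_0$:
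\begin{enumerate}
\item[(i)] $\mu_y^{\cE}(P_0^n(y))\ge e^{-n(\chi+\eps)}$ and $\mu_y^\eta(P_0^n(y))\le e^{-n(\chi-\eps)}$;
\item[(ii)] $f^{-j\ell}y\in K$ for at least half of the integers $1\le j\le n/\ell$;
\item[(iii)] $yB_r\subset\xi(y)$.
\end{enumerate}
Put $\mu_n=\mu_x^{f^n\eta}$. By the reverse martingale theorem, for a set of $x$ of positive measure, $\mu_n(\Omega)$ converges to a positive limit. Fix such a typical $x$. Write $S=S(x)=\exp\mathfrak s$ and $h(\pi x)=\Gamma g$.

\emph{Many returns.} We have $\mu^\cE_y=\mu^\cE_x$ for $\mu_n$-almost every $y$. By (i), up to a $\mu_n$-null set, $\Omega$ is covered by $e^{bn(\chi+\eps)}$ atoms of $P_0^{bn}$. Let $\Omega'$ be the part of $\Omega\cap(f^n\eta)(x)$ lying in one of these atoms, chosen to maximize $\mu_n(\Omega')$. By (i) again, the atoms of $\eta$ meeting $\Omega'$ have total $\mu_n$-measure at least $e^{-2\eps bn-o(n)}=e^{-\kappa n/2-o(n)}$.

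\emph{The returns are spread out.} Let $Q\in\Pol_D$. The atoms of the partitions $f^{j\ell}\eta$, $0\le j\le n/\ell$, inside $(f^n\eta)(x)$ form a finite tree. Suppose that $y\in\Omega$ satisfies $|Q(y)|<\rho\sup_{\eta(y)}|Q|$. At each level $j$ with $f^{-j\ell}y\in K$, the branch leading to $y$ avoids the children singled out by Lemma~\ref{l.noncon}. These children have conditional measure at least $\rho$. By (ii), the atoms $\eta(y)$ of all such $y$ have total $\mu_n$-measure at most $(1-\rho)^{n/2\ell}=e^{-\kappa n}$. So, for large $n$ and every $Q$, some $y\in\Omega'$ satisfies
\begin{equation}\label{e.spread}
|Q(y)|\ge\rho\sup\nolimits_{\eta(y)}|Q|.
\end{equation}

The points of $\Omega'$ have the form $xs$ with $s\in S$ and $|\log s|\le e^{Cn}$. Fix one of them, $xs_0$. Apply \eqref{e.spread} to $Q(xs)=\varphi(\log(ss_0^{-1}))$, where $\varphi$ is a linear form of norm $1$ on $\mathfrak s$. By (iii), and since the group law is polynomial, the right side of \eqref{e.spread} is at least $e^{-Cn}$ for large $n$. Choosing $\varphi$ to vanish on the vectors already found, we obtain successively $xs_1,\dots,xs_k\in\Omega'$ with
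\[
\big|\log(s_1s_0^{-1})\wedge\dots\wedge\log(s_ks_0^{-1})\big|\ge e^{-Cn}.
\]

\emph{Rational approximations.} The points $xs_j$ share their itinerary up to time $bn$, and $h$ is H\"older. So $gs_j=\gamma_jgs_0e_j$, with $\gamma_j\in\Gamma$ and $|\log e_j|\le Ce^{-cbn}$. It follows that
\[
\big|\log\gamma_j-\Ad(g)\log(s_js_0^{-1})\big|\le e^{Cn-cbn}.
\]
The set $\log\Gamma$ lies in a lattice of the Lie algebra $\mathfrak n$ of $N$. So
\[
\omega_n=\log\gamma_1\wedge\dots\wedge\log\gamma_k
\]
lies in a fixed lattice of $\bigwedge^k\mathfrak n$. It has norm at most $e^{Cn}$. It is within $e^{Cn-cbn}$ of a vector of norm at least $e^{-Cn}$ on the line $\bigwedge^k\Ad(g)\mathfrak s$.

If $b$ is large, then $\omega_n\ne0$, and the area of the parallelogram spanned by $\omega_n$ and $\omega_{n+\ell}$ tends to $0$. These are lattice vectors, so this area is eventually $0$. Thus the direction of $\omega_n$ is eventually constant, and equals $\bigwedge^k\Ad(g)\mathfrak s$. Hence $\Ad(g)\mathfrak s$ is rational. By Malcev's criterion \cite[Theorem 5.1.11]{CG}, $\Gamma\cap gSg^{-1}$ is cocompact in $gSg^{-1}$. So $\Gamma gS$ is compact.
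\end{proof}

\subsection{Proof of Theorem~\ref{t.B}}
Put
\[
\cL(\pi x)=\pi(\cU(x))=h^{-1}\big(h(\pi x)S(x)\big).
\]
This depends only on $\pi x$, by Lemma~\ref{l.subgroup}, and it is compact by Proposition~\ref{p.closed}. The map $\pi\colon\cU(x)\to\cL(\pi x)$ is both a covering and an analytic immersion. So $\cL(\pi x)$ is an analytic submanifold. Items (1) and (3) follow.

The function $\cL\circ\pi$ is constant on the atoms of $f^n\eta$. So the conditional measure given $\cL$ is an average of the measures $\pi_*\mu_x^{f^n\eta}$. By Lemma~\ref{l.flat} these are absolutely continuous on $\cL$. They are equivalent to its volume as soon as the atom covers $\cL$, which happens for large $n$. This proves (2).

On a torus, $S(x)$ is a rational subspace, so it takes countably many values. Since $S(fx)=AS(x)$, recurrence and ergodicity show that these values form one periodic cycle. \qed

\section{Proofs of the applications}\label{s.cor}

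We use the following standard facts. An expanding map of class $C^2$ has a unique absolutely continuous invariant measure, which is ergodic and fully supported. Ergodic components of $u$-Gibbs measures are $u$-Gibbs, and the closure of the forward orbit of any unstable leaf carries a $u$-Gibbs measure \cite{PS}, \cite[Chapter 11]{BDV}.

\subsection{Proof of Corollary~\ref{c.1}}
The facts above show that (a) implies (b). Under (c), the submanifolds given by Theorem~\ref{t.B} for an ergodic $u$-Gibbs measure equal $\T^d$, which gives (a).

Suppose that (c) fails for a proper subtorus $S$ with $A^kS=S$. The cosets containing the image of an unstable leaf form a non-empty closed subset of $\T^d/S$, forward invariant under $A^k$. It contains a minimal set, which is nowhere dense because $A^k$ is expanding on $\T^d/S$. A leaf lying over this minimal set has a nowhere dense forward orbit. So (b) fails. \qed

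\subsection{Proof of Corollary~\ref{c.2}}
Let $\varphi$ conjugate $f$ to $g$. Lift the absolutely continuous invariant measure of $f$ to the graph of $\varphi$. This is an ergodic measure of $f\times g$, and the graphs of $\varphi$ over the unstable leaves form a Gibbs lamination for it.

Apply Theorem~\ref{t.B} with the conjugacy $h\times(h\circ\varphi^{-1})$, which sends the graph of $\varphi$ to the diagonal. By item (2), a typical $\cL(p)$ lies in the graph. So it corresponds to a coset of a periodic subtorus of the diagonal. By item (1) and condition (c), this subtorus is the whole diagonal. Hence the graph of $\varphi$ is an analytic submanifold.

Each of its two projections to $\T^d$ is an analytic homeomorphism which conjugates two expanding maps. The critical set of such a map is closed and completely invariant, and it is proper by Sard's theorem. Since the iterated preimages of any point are dense, it is empty. So both projections are analytic diffeomorphisms, and so is $\varphi$. \qed

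\end{document}
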